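\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\Qf}{\mathcal Q}
\newcommand{\V}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\tN}{\widetilde N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{#1.}\ }
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[The competitive ratio of Harmonic]{The competitive ratio of the Harmonic algorithm is $k^{2+o(1)}$}
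\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Harmonic algorithm for the $k$-server problem answers a request with a server chosen with probability inversely proportional to its distance. Raghavan and Snir showed that its competitive ratio is at least $k(k+1)/2$, and this is conjectured to be the true value. The best published upper bound is $2k^4$. We prove that the ratio is $k^{2+o(1)}$, against adaptive online adversaries and uniformly over metric spaces. The proof rests on a symmetrisation argument resembling one used in the problem of minimising a commute time. We apply it both to individual servers and to a fluid version of the algorithm.
\end{abstract}
\maketitle

\section{Introduction and motivation}
\subsection{Introduction}
Suppose that $k$ servers stand at points of a metric space and that requests arrive one at a time. Each request is a point of the space. A server must be brought to it, at a cost equal to the distance travelled. The \emph{Harmonic} algorithm does nothing if the requested point $a$ is occupied. Otherwise it moves the server at $y$ with probability proportional to $1/d(y,a)$.

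An \emph{adaptive online adversary} \cite{BBKTW} has $k$ servers of its own. It makes a bounded number of requests, chooses each one knowing the algorithm's earlier moves, and serves it before the algorithm does. Let $c_k$ be the least $c$ such that, in every metric space and for every such adversary,
\[
\mathbb E[\text{cost of Harmonic}]\le c\,\mathbb E[\text{cost of the adversary}]+c',
\]
where $c'$ depends only on $k$ and the initial positions.

\begin{problem}\label{prob}
How fast does $c_k$ grow?
\end{problem}

Raghavan and Snir \cite{RS} proved that $c_k\ge k(k+1)/2$, and equality is a long-standing conjecture (see \cite{BCNR,CFK}). We show that the conjectured exponent is the correct one.

\begin{theorem}\label{main}
For every $\eps>0$ there is a constant $C_\eps$ such that $c_k\le C_\eps k^{2+\eps}$ for all $k$. Hence $c_k=k^{2+o(1)}$.
\end{theorem}

We do not obtain the exact value $k(k+1)/2$.

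\subsection{Motivation and earlier work}
The work function algorithm is now known to have the optimal deterministic ratio $k$ \cite{CKZ}, but it depends on the whole history of requests. Harmonic keeps no memory and answers a request in $O(k)$ operations. Grove \cite{Grove} proved that $c_k$ is finite, and Bartal and Grove \cite{BG} that $c_k=O(2^k\log k)$. Electrical networks entered the subject in \cite{CDRS}. They were used in \cite{BCNR} to prove the conjectured bound against a lazy adversary. Recently Huang \cite{Huang} proved that $c_k\le2k^4$.

A related symmetrisation appears in the paper of Jacka and Hern\'andez-Hern\'andez \cite{JH}. They express the mean commute cost of a diffusion as a double integral against its scale and speed measures. They symmetrise the integrand and bound each pair of terms by the inequality of arithmetic and geometric means. They then pass from the static problem to the dynamic one by verifying a Bellman process. Our proof has similar steps. In place of the double integral we have a sum over pairs of the adversary's positions, and the triangle inequality makes the pairwise bound work (Lemma \ref{sym}).

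Huang's potential combines a corrected electrical energy with the distances from the algorithm's servers to assigned positions of the adversary. Our function $F$ in \eqref{F} and the assignment in Section \ref{dyn} are of that kind, and we claim no novelty for them. Such an energy grows quadratically with the number of servers that gather in one place, and this can cost a factor $k^2$. We therefore use it only away from crowds. Requests made inside a crowd are paid for by a second potential, built from a fluid version of the algorithm.

The fluid potential is a time-discretised transport action in the manner of \cite{BB,Maas}. We vary it by running a flow on only part of a path, a device from \cite{DS}. Balls with exponentially distributed radii are a standard tool of metric decomposition \cite{Bartal}.

Section \ref{not} contains notation and the network inequalities. Section \ref{fluid} treats the fluid problem, and Section \ref{stat} the problems in which the servers stand on the adversary's positions. Section \ref{dyn} deduces Theorem \ref{main}, and Section \ref{ex} recalls the lower bound. The longer proofs are in the appendix.

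\section{Notation and some network inequalities}\label{not}
Fix $\eps\in(0,1/50]$. Since each $c_k$ is finite \cite{BG}, we may take $k$ large in terms of $\eps$. Put
\[
\ell=\log k,\qquad B=e^{\sqrt\ell}.
\]
The symbols $O$ and $o$ are uniform in everything except $\eps$. We write $f\preceq g$ if $f\le O(\ell^{O(1)})g$, and $\tO(g)$ for a quantity whose modulus is $\preceq g$. Note that $B$ eventually exceeds any power of $\ell$, while $B=k^{o(1)}$.

We work with a metric $d$ on $\{1,\dots,k\}$, whose elements we call \emph{sites}. Another metric $d'$ is a \emph{$\delta$-move of $d$ at $b$} if $|d'-d|\le\delta$ and the two agree on pairs not containing $b$. Convex combinations of $d$ and $d'$ are again metrics.

Measures on sites are vectors, $e_x$ is the unit mass at $x$, and $|\lambda|$ is the total mass of $\lambda$. The counting measure is $N$. Define
\[
\lambda[x,t]=\sum_{y:\,d_{xy}\le t}\lambda_y,\qquad
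\lambda(x,t)=\sum_y\frac{t}{t+d_{xy}}\lambda_y,\qquad \lambda(x,0)=\lambda_x .
\]
Then $\lambda(x,t)$ increases and $\lambda(x,t)/t$ decreases with $t$. Also $\lambda[x,t]\le2\lambda(x,t)$, and $\lambda(x,t)\le2\lambda(y,t)$ when $d_{xy}\le t$. We use these facts without comment. If $a_i\ge0$ have partial sums $S_i$ and total $S$, and $s>0$, then
\begin{equation}\label{sums}
\sum_i\frac{a_i}{s+S_i}\le\log\Bigl(1+\frac Ss\Bigr),\qquad
\sum_i\frac{a_i}{(s+S_i)^2}\le\frac1s .
\end{equation}
In particular $\sum_y1/N(x,d_{xy})\preceq1$.

A strictly positive measure $\lambda$ on a set of sites defines a network with conductances $\lambda_x\lambda_y/d_{xy}$. Its Dirichlet form and Laplacian are
\[
\D_\lambda(v)=\sum_{x<y}\lambda_x\lambda_y\frac{(v_x-v_y)^2}{d_{xy}},\qquad
(L_\lambda v)_x=\lambda_x\sum_{y\ne x}\lambda_y\frac{v_x-v_y}{d_{xy}} .
\]
A charge $\sigma$ with total zero has energy
\[
\En_\lambda(\sigma)=\max_v\{\ip v\sigma-\tfrac12\D_\lambda(v)\},
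\]
attained where $L_\lambda v=\sigma$. Thus $2\En_\lambda(e_x-e_y)$ is the effective resistance, which is proportional to the mean commute time between $x$ and $y$ \cite{CRRST}. The mean effect on a measure $\mu$ of a request at $a$ is the vector
\[
P_a\mu=\sum_{x\ne a}\frac{\mu_x}{d_{ax}}(e_a-e_x).
\]
Following the linear flow $\dot\mu=P_a\mu$ will be called \emph{pulling} $\mu$ to $a$. Pulling preserves total mass, positivity and inequalities between measures.

\begin{lemma}\label{sym}
Given $v$ and a site $a$, put $g_x=(v_x-v_a)/d_{ax}$ and $S=\sum_{x\ne a}(L_\lambda v)_xg_x$. Then
\begin{enumerate}
\item[(i)] $S\ge-\frac12\gamma^2$, where $\gamma=\sum_{x\ne a}\lambda_xg_x=-(L_\lambda v)_a/\lambda_a$;
\item[(ii)] $2S+\frac{d}{ds}\D_{\lambda+sP_a\lambda}(v)\big|_{s=0}\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $v_a=0$ and write $d_x=d_{ax}$. Sums below omit $a$. Symmetrising gives
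\[
S=\lambda_a\sum_x\lambda_xg_x^2+\sum_{x<y}\lambda_x\lambda_y\frac{(v_x-v_y)(g_x-g_y)}{d_{xy}} .
\]
By the inequality of arithmetic and geometric means,
\[
(v_x-v_y)(g_x-g_y)\ge2\sqrt{d_xd_y}\,|g_xg_y|-(d_x+d_y)g_xg_y\ge-d_{xy}g_xg_y,
\]
since $0\le d_x+d_y-d_{xy}\le2\sqrt{d_xd_y}$. Summing proves (i). The expression in (ii) equals
\[
\sum_x(\lambda_a+\lambda_x)\lambda_xg_x^2+
\sum_{x<y}\frac{\lambda_x\lambda_y}{d_xd_y}\Bigl[v_x^2+v_y^2+\frac{d_y-d_x}{d_{xy}}(v_x^2-v_y^2)\Bigr],
\]
and each bracket is non-negative.
\end{proof}

\begin{lemma}\label{pull}
Let $|\mu|=|\lambda|$. If $\mu$ is pulled to $a$ and $\lambda$ is held fixed, then $\En_\lambda(\mu-\lambda)$ has derivative at most $\frac12\bigl((\mu_a/\lambda_a)^2-1\bigr)$. If both are pulled to $a$, then it does not increase.
\end{lemma}

\begin{proof}
Let $L_\lambda v=\mu-\lambda$, so that $\gamma=1-\mu_a/\lambda_a$. The first derivative is $\ip v{P_a\mu}=-\gamma-S\le-\gamma+\gamma^2/2$. The second is $-\frac12$ times the expression in Lemma \ref{sym}(ii).
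\end{proof}

\begin{lemma}\label{grad}
Suppose that $|(L_\lambda v)_x|\le\lambda_x$ for all $x$, and put $\Gamma(x)=\sum_{w\ne x}\lambda_w(v_x-v_w)^2/d_{xw}$. For $x\ne y$ write $\Lambda=\lambda(x,d_{xy})$. Then
\begin{enumerate}
\item[(i)] $|v_x-v_y|=O(d_{xy}/\Lambda)$;
\item[(ii)] $\sum_{w\ne x}\lambda_x\lambda_w(v_x-v_w)^2/d_{xw}^2=O(1)$;
\item[(iii)] $\Gamma(x)-\Gamma(y)\le O\bigl(1+\log(|\lambda|/\Lambda)\bigr)d_{xy}/\Lambda$.
\end{enumerate}
Moreover, if $\lambda\ge1$ then $\En_\lambda(e_x-e_y)=O(d_{xy}/\Lambda)$.
\end{lemma}

\section{The fluid control problem}\label{fluid}
Let $X$ be a set of sites and $J=\lceil3\ell\rceil$, so that $(3/2)^J>k$. We ask how cheaply the uniform measure on $X$ can be steered to a given measure in $J$ steps.

\begin{definition}
For a strictly positive measure $\mu$ on $X$ with mass $|X|$, put
\[
\Psi(\mu)=\inf\sum_{j=0}^{J-1}\En_{\mu^j}(\mu^{j+1}-\mu^j).
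\]
The infimum is over \emph{chains} of strictly positive measures of mass $|X|$ with $\mu^0\equiv1$, $\mu^J=\mu$ and $\mu^{j+1}\le2\mu^j$.
\end{definition}

One such chain is $\mu^j=1+\frac{2^j-1}{2^J-1}(\mu-1)$. Clearly $\Psi\ge0$ and $\Psi(1)=0$.

\begin{theorem}\label{psi}
The function $\Psi$ extends continuously to all non-negative measures of mass $|X|$, and has the following properties.
\begin{enumerate}
\item[(i)] If $0<\gamma\le3/2$ and $\mu_b<\gamma^J$, then the upper derivative of $\Psi$ when $\mu$ is pulled to $b\in X$ is at most $(\gamma^2-1)/2$.
\item[(ii)] If $\mu_x>0$ and $\Lambda=\mu(x,d_{xy})$, then the upper derivative of $\Psi$ in the direction $e_y-e_x$ is $\preceq(1+\log(k/\Lambda))\,d_{xy}/\Lambda$.
\item[(iii)] A $\delta$-move changes $\Psi(\mu)$ by $\tO(\delta)$.
\end{enumerate}
\end{theorem}

Thus pulling to a nearly empty site lowers $\Psi$ at a fixed rate. Pulling to any site raises it at rate at most $5/8$, however much mass has gathered there.

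\section{The static problems}\label{stat}
Now let $q$ be an integer-valued measure of mass $k$, representing servers that stand on the sites. A site $a$ is \emph{empty} if $q_a=0$. For a function $\Phi(q)$, which also depends on $d$, define
\[
\A_a\Phi(q)=\sum_{x\ne a:\ q_x>0}\frac{q_x}{d_{ax}}\bigl[\Phi(q+e_a-e_x)-\Phi(q)\bigr].
\]
Define $\A^+_a\Phi$ in the same way, with each bracket replaced by its positive part.

\begin{definition}
We call $\Phi$ \emph{$K$-regular} if, for all $q$ and $d$,
\begin{enumerate}
\item[(R1)] $\A_a^+\Phi\le K$ for every site $a$;
\item[(R2)] a $\delta$-move changes $\Phi$ by at most $K\delta$;
\item[(R3)] $\Phi\ge-K\diam d$.
\end{enumerate}
\end{definition}

\begin{definition}
A site $a$ is \emph{crowded} if, for some $r$,
\begin{equation}\label{crowd}
q[a,r]>B^3k^{9\eps}N[a,B^4r]^{1+2\eps}.
\end{equation}
Let $n^*(a)$ be the least value of $N[a,B^4r]$ among such $r$, with $n^*(a)=\infty$ if $a$ is not crowded.
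\end{definition}

\begin{theorem}\label{sparse}
There is a $k^{37\eps}$-regular function $\Phi_0$ such that $\A_a\Phi_0\le-1/k$ whenever $a$ is empty and not crowded.
\end{theorem}

\begin{theorem}\label{dense}
There is a $k^{6\eps}$-regular function $\Phi_1$ such that $\A_a\Phi_1\le k^{-5}$ whenever $a$ is empty, and $\A_a\Phi_1\le-k^{-\eps}$ whenever $a$ is empty and crowded.
\end{theorem}

\begin{remark}
For $\Phi_0$ we spread the servers of a crowd over many sites before taking an energy. For $\Phi_1$ we match the servers in each ball to a fluid, and charge $\Psi$ for the fluid. The matching absorbs the fluctuations of individual servers. It can also conceal an empty site by placing fluid there. We shall see that this matters for only a small proportion of the possible prices of transport, so we average over the price.
\end{remark}

\section{The dynamic problem}\label{dyn}
We now allow the adversary to move and the algorithm's servers to stand anywhere.

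\begin{theorem}\label{verify}
Suppose that $K\ge1$, that $\Phi$ is $K$-regular, and that $\A_a\Phi\le-1/(2k)$ whenever $a$ is empty. Then $c_k=O(k^2K\log k)$.
\end{theorem}

\begin{proof}
We may suppose that the adversary starts from $k$ distinct points, enlarging the space if necessary, and moves a single server only when the request is not already covered. By the triangle inequality this raises its cost by at most a constant. Its servers then always occupy distinct points. We take them as the sites.

Assign each of the algorithm's servers to a site, arbitrarily at first, and reassign it to $a$ whenever it moves to a request at the site $a$. Let $q_b$ be the number assigned to $b$. Let $\delta_{b,1}\ge\delta_{b,2}\ge\cdots$ be their distances from $b$, and put
\[
Y=\Phi(q)+2K\sum_b\sum_{j\le q_b}\frac{\delta_{b,j}}j .
\]
A move of length $\delta$ by the adversary raises $Y$ by $O(K\delta\log k)$.

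Consider a request at a site $a$ where the algorithm has no server. Put $u_y=1/d(y,a)$ for each of its servers $y$, and let $\delta_y$ be the distance from $y$ to its assigned site. Deleting the $i$th distance from the list at $b$ changes the inner sum by at most
\[
-\frac{\delta_{b,i}}i+\delta_{b,i}\sum_{j=i+1}^{q_b}\Bigl(\frac1{j-1}-\frac1j\Bigr)=-\frac{\delta_{b,i}}{q_b}.
\]
Appending a zero to the list at $a$ changes nothing.

For $b\ne a$ with $q_b>0$, let $\Delta_b$ be the larger of $\Phi(q+e_a-e_b)-\Phi(q)$ and $-2Kd_{ab}/q_b$. By (R1), $|\Delta_b|\le2Kd_{ab}/q_b$. The sum $\sum_bq_b\Delta_b/d_{ab}$ equals $\A_a\Phi$ if no term was truncated, and is at most $-K$ otherwise. If $y$ is assigned to $b$ then $|u_y-1/d_{ab}|\le u_y\delta_y/d_{ab}$, so
\[
u_y\bigl(\Delta_b-2K\delta_y/q_b\bigr)\le\Delta_b/d_{ab}.
\]
A server assigned to $a$ has $u_y\delta_y=1$. Hence, if $\Delta_yY$ denotes the change in $Y$ when $y$ moves,
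\[
\sum_yu_y\,\Delta_yY\le\sum_{b\ne a}\frac{q_b\Delta_b}{d_{ab}}-2K\one_{\{q_a\ge1\}}\le-\frac1{2k}.
\]
The mean cost of the step is $k/\sum_yu_y$. It follows that, for a suitable constant $C$,
\[
(\text{cost of Harmonic})+2k^2Y-Ck^2K\log k\,(\text{cost of the adversary})
\]
is a supermartingale. Finally $Y\ge-K\diam d$, and $\diam d$ exceeds its initial value by at most the adversary's cost.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $\Phi_0+2k^{38\eps}\Phi_1$ is $3k^{44\eps}$-regular. At an empty site its drift is at most $k^{37\eps}-2k^{37\eps}$ if the site is crowded, and at most $-1/k+2k^{38\eps-5}$ if it is not. Theorem \ref{verify} gives $c_k\preceq k^{2+44\eps}$, and $\eps$ is arbitrary.
\end{proof}

\section{An example and some final remarks}\label{ex}
\begin{example}[Raghavan and Snir \cite{RS}]
Take $k+1$ points, with $d(a,b)=1$ and every other distance equal to $L$. The adversary moves one server back and forth between $a$ and $b$. After each move it requests the algorithm's vacant point until the two configurations agree. The vacant point performs the random walk with conductances $1/d$. By the commute identity \cite{CRRST}, a round trip costs Harmonic $k(k+1)$ times the effective resistance between $a$ and $b$, on average. That resistance tends to $1$ as $L\to\infty$, while the adversary pays $2$. So $c_k\ge k(k+1)/2$.
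\end{example}

\begin{remark}
Theorem \ref{verify} already loses a logarithm, and the thresholds in \eqref{crowd} lose more. Whether $c_k=O(k^2)$, and whether $c_k=k(k+1)/2$, remain open.
\end{remark}

\appendix
\section{Proofs}

\subsection*{Proof of Lemma \ref{grad}}
(i) For $x\ne y$ put $\Pi_w=d_{xy}+d_{xw}+d_{yw}$ and $\rho(x,y)=(\sum_w\lambda_w/\Pi_w)^{-1}$. This lies between $d_{xy}/\lambda(x,d_{xy})$ and twice that number. Choose $x,y$ to maximise $A=(v_x-v_y)/\rho(x,y)$. We suppose that $A>10^4$ and derive a contradiction.

Write $\delta=d_{xy}$, $S=(v_x-v_y)/\delta$ and $\eta_w=\Pi_w-2\delta$. Let $\mathbf P,\mathbf E$ refer to the probability $\lambda_w\rho(x,y)/\Pi_w$ on sites, and put $\kappa=\mathbf E(2\delta/\Pi)\le1$. Define
\[
T_w(x,y)=\frac{v_x-v_w}{d_{xw}}-\frac{v_y-v_w}{d_{yw}},\qquad\text{with }0/0=0 .
\]
For any two sites, $\sum_w\lambda_wT_w\le2$. If $0<d_{xw}\le d_{yw}$ then
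\begin{equation}\label{Tw}
T_w(x,y)=\frac{v_x-v_y}{d_{yw}}-\Bigl(\frac1{d_{xw}}-\frac1{d_{yw}}\Bigr)(v_w-v_x).
\end{equation}
When $w=x$ only the first term is present. The case $d_{yw}\le d_{xw}$ is symmetric.

Replacing $x$ by $w\ne y$ raises every perimeter $\Pi$ by at most $\eta_w$. The function $\eta\mapsto(\sum_b\lambda_b/(\Pi_b+\eta))^{-1}$ is concave, so
\begin{equation}\label{side}
v_w-v_x\le A\bigl(\rho(w,y)-\rho(x,y)\bigr)\le\tfrac12S\kappa\eta_w\le Sd_{xw}.
\end{equation}
Similarly $v_y-v_w\le\frac12S\kappa\eta_w\le Sd_{yw}$. Put $m_w=\min(d_{xw},d_{yw})$ and
\[
\vartheta_w=\frac{|d_{xw}-d_{yw}|\,\eta_w}{2\delta m_w}\in[0,1],\qquad\vartheta_x=\vartheta_y=0 .
\]
Then \eqref{Tw} gives $T_w(x,y)\ge2S\delta(1-\kappa\vartheta_w)/\Pi_w$, and so $A(1-\kappa\mathbf E\vartheta)\le1$. Hence both $\mathbf E(1-\vartheta)$ and $1-\kappa=\mathbf E(\eta/\Pi)$ are below $10^{-4}$. Since $\vartheta_w\ge\frac12$ implies $m_w\le\eta_w$, Markov's inequality gives $\mathbf P(m>\delta/10)<1/100$.

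Let $x'$ maximise $v_w-2S(d_{xw}-\delta/10)_+$ over $w$, and let $y'$ minimise $v_w+2S(d_{yw}-\delta/10)_+$. By \eqref{side}, $d_{xx'}$ and $d_{yy'}$ are at most $\delta/5$. Also $v_{x'}-v_{y'}\ge S\delta$. We have $v_w-v_{x'}\le2Sd_{x'w}$ for all $w$, and $v_w\le v_{x'}$ when $d_{xw}\le\delta/10$. The corresponding statements hold for $y'$.

Now apply \eqref{Tw} to $x',y'$. It gives $T_w(x',y')\ge S\delta/\Pi_w$ if $m_w\le\delta/10$, and $T_w(x',y')\ge-20S\delta/\Pi_w$ in any case. Thus $2\ge A(1-21/100)$, a contradiction.

\smallskip
(ii) Use (i) and \eqref{sums}, with the sites in order of distance from $x$.

\smallskip
(iii) Write $\delta=d_{xy}$ and $d_w=d_{xw}$. Since $d_{yw}\le\delta+d_w$,
\[
\Gamma(x)-\Gamma(y)\le\sum_{w\ne x}\frac{\lambda_w(v_x-v_w)^2\,\delta}{d_w(\delta+d_w)}
+2|v_x-v_y|\sum_w\frac{\lambda_w|v_x-v_w|}{\delta+d_w}.
\]
Put $C(t)=\lambda(x,t)/t$, so that $|v_x-v_w|=O(1/C(d_w))$ by (i).

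The sites with $d_w\le\delta$ contribute $O(\sum\lambda_wd_w^{-1}C(d_w)^{-2})$ to the first sum. Here $4C(d_w)$ is at least $C(\delta)$ plus the sum of $\lambda_b/d_b$ over $d_w\le d_b\le\delta$. So this is $O(1/C(\delta))=O(\delta/\Lambda)$ by \eqref{sums}. The same sites contribute $O(1)$ to the second sum.

The remaining sites contribute $O(\delta\sum\lambda_w\lambda(x,d_w)^{-2})=O(\delta/\Lambda)$ to the first sum. They contribute $O(\sum\lambda_w/\lambda(x,d_w))=O(1+\log(|\lambda|/\Lambda))$ to the second.

\smallskip
For the last assertion, use the paths $x,w,y$ and the edge $xy$. When $\lambda\ge1$ they show, for every $f$, that $2\D_\lambda(f)\ge(f_x-f_y)^2\sum_w\lambda_w/(d_{xw}+d_{wy})$.\qed

\subsection*{Proof of Theorem \ref{psi}}
We modify an arbitrary chain ending at $\mu$. All the estimates are uniform in the chain, so they pass to the infimum.

(i) Let $j$ be the first index with $\mu^{j+1}_b\le\gamma\mu^j_b$. It exists, and $\mu^j_b\ge\gamma^j$. Pull $\mu^{j+1},\dots,\mu^J$ to $b$ for a time $s$. The ratio $\mu^{j+1}_b/\mu^j_b$ stays below $\gamma+Cs$, where $C$ depends only on $k$, $d$ and $\gamma$. So for small $s$ we still have a chain. By Lemma \ref{pull} the later steps do not gain energy, and step $j$ gains at most $s((\gamma+Cs)^2-1)/2$.

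(ii) Let $j$ be the first index with $\mu^{j+1}_y\le\frac32\mu^j_y$, so that $\mu^j_y\ge1$. For $s<\min(\mu_x,\frac12)$, add $s2^{i-J}(e_y-e_x)$ to $\mu^i$ for every $i>j$. Because $\mu^i\ge2^{i-J}\mu$, the measures remain positive. The differences $2\mu^i-\mu^{i+1}$ are unchanged for $i>j$, and the constraint at step $j$ still holds.

Let $v$ be the potential of step $i\ge j$. Lemma \ref{grad} applies to it with $\lambda=\mu^i$. The derivative in $s$ of the energy of this step is at most
\[
2^{i-J}\bigl(2|v_x-v_y|+(\Gamma(x)-\Gamma(y))_+\bigr).
\]
Since $\mu^i(x,d_{xy})\ge2^{i-J}\Lambda$, summing over $i$ gives (ii).

For fixed $d$, $\Lambda$ is bounded below, so $\Psi$ is Lipschitz and extends to the boundary. The finite-step forms of (i) and (ii) extend with it.

(iii) The set of chains does not depend on $d$. Interpolate linearly between the metrics. By Lemma \ref{grad}(ii), each energy changes by $O(\delta)$.\qed

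\subsection*{Proof of Theorem \ref{sparse}}
Put $Q=k^{12\eps}$ and $r(x,\tau)=\tau/N(x,\tau)$, which increases with $\tau$. A server at $x$ with \emph{height} $\tau>0$ is spread according to the probability
\[
\pi_{x,\tau}(b)=\frac{r(x,\tau)}{\tau+d_{xb}},
\]
and we set $\pi_{x,0}=e_x$. Let $\psi(u)=(e^{-2\ell u}-k^{-2})_+$, which vanishes for $u\ge1$. A \emph{lift} of $q$ is a finitely supported measure $M(dx,d\tau)$ with first marginal $q$ such that
\begin{equation}\label{lift}
\int\psi\Bigl(\frac{\tau+d_{xb}}t\Bigr)dM\le QN(b,t)\qquad\text{for all $b$ and all }t>0 .
\end{equation}
Giving every server the height $\diam d$ produces a lift. Let $\nu=\int\pi_{x,\tau}\,dM$, let $G$ be the pseudo-inverse of $L_N$, and define
\begin{equation}\label{F}
F(\nu)=\tfrac12\ip\nu{G\nu}+\tfrac12\sum_x(\nu_x-1)G_{xx},\qquad
\Phi_0(q)=\inf_M\Bigl\{F(\nu)+Q^2\!\int r\,dM\Bigr\}.
\end{equation}
Lemma \ref{grad}(i) gives $G_{xx}=O(\diam d/k)$, and (R3) follows. For the other properties we modify an arbitrary lift, with estimates that are uniform in the lift.

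\step{Preliminary estimates}
By \eqref{lift}, $M\{\tau+d_{xb}\le t\}\preceq QN(b,t)$. Summing over dyadic values of $N(b,t)$ gives
\begin{equation}\label{load}
\nu_b\le\int\frac{2\,dM}{N(b,\tau+d_{xb})}\preceq Q .
\end{equation}
Call $f$ \emph{smooth} if $|f_x-f_y|\preceq r(x,d_{xy})$ for all $x,y$. By Lemma \ref{grad}(i), $G\nu/Q$ is smooth. So is $x\mapsto G_{xx}$, since $G_{xx}-G_{yy}=\ip{e_x-e_y}{G(e_x+e_y)}$. Thus $\nabla F(\nu)/Q$ is smooth.

Let $f$ be smooth and $\bar f=\ip f{\pi_{x,\tau}}$. By \eqref{sums}, $|\bar f-f_x|\preceq r(x,\tau)$, and so
\begin{equation}\label{osc}
\frac{|f_b-\bar f|}{\tau+d_{xb}}\preceq\frac1{N(x,\tau+d_{xb})}.
\end{equation}
With $\delta=d_{xx'}+|\tau-\tau'|$, we claim that
\begin{equation}\label{cloud}
|\ip f{\pi_{x',\tau'}-\pi_{x,\tau}}|+|r(x',\tau')-r(x,\tau)|\preceq\frac\delta{N(x,\tau+\delta)} .
\end{equation}
If $\delta\ge\tau$, compare the two averages with $f_x$ and $f_{x'}$. Every term is then $\preceq r(x,\tau+\delta)$. If $\delta<\tau$, the numbers $c_b=1/(\tau+d_{xb})$ and $c_b'=1/(\tau'+d_{x'b})$ satisfy $|c_b'-c_b|\le\delta c_bc_b'$. The left side of \eqref{cloud} is then at most
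\[
\delta\sum_b\pi_{x',\tau'}(b)\,c_b\bigl(|f_b-\bar f|+r(x,\tau)\bigr),
\]
and \eqref{osc} applies.

\step{Property (R1)}
When a server moves from $x$ to $a$, take a share $1/q_x$ of the part of $M$ at $x$, and send $(x,\tau)$ to $(a,\tau+d_{ax})$. No distance $\tau+d_{xb}$ decreases, so the result is a lift. As $F$ is quadratic, its increment is given by its gradient at the midpoint. By \eqref{cloud} the cost is $\preceq Q^2d_{ax}/N(a,\tau+d_{ax})$ per unit mass. Hence $\A_a^+\Phi_0\preceq Q^3$ by \eqref{load}.

\step{The drift}
Let $a$ be empty and not crowded, so that $q[a,t]\le k^{11\eps+o(1)}N(a,t)$ for all $t$. This time send the share to $(a,0)$. The integral in \eqref{lift} can increase only if $d_{ab}<t$. It is then at most $q[a,2t]+1\le QN(b,t)$, so we again have a lift.

Put $w=G(\nu+e_a)$ and $g_b=(w_b-w_a)/d_{ab}$. For any probability vector $\pi$, convexity gives
\[
F(\nu+e_a-\pi)-F(\nu)\le\sum_b\pi(b)(w_a-w_b).
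\]
We also have $\pi_{x,\tau}(b)\,|d_{ab}-d_{ax}|\le r(x,\tau)$. The total drift of the expression in braces in \eqref{F} is therefore at most
\[
-\sum_{b\ne a}\nu_bg_b-\Bigl(Q^2-\sum_{b\ne a}|g_b|\Bigr)\int\frac{r(x,\tau)}{d_{ax}}\,dM .
\]
The last integral is at least $\nu_a$, and $\sum|g_b|\preceq Q$ by Lemma \ref{grad}(i). Now $L_Nw=\nu+e_a-(1+1/k)$, so Lemma \ref{sym}(i) applies with $\gamma=1/k-\nu_a$. It gives
\[
-\sum_{b\ne a}\nu_bg_b\le-\Bigl(1+\frac1k\Bigr)\gamma+\frac{\gamma^2}2\le-\frac1k+\nu_a+\frac{\nu_a^2}2 .
\]
Since $\nu_a\preceq Q$, the drift is at most $-1/k$.

\step{Property (R2)}
It suffices to treat a $\delta$-move at $z$ with $\delta$ small relative to the least distance $d_{\min}$. Raise all heights at $z$ by $\ell^2\delta$. At each $(x,\tau)$ with $x\ne z$, put $D=\tau+d_{xz}$ and raise a fraction $\ell^2\delta/D$ of the mass by $D$. By \eqref{load} and \eqref{cloud} this costs $\tO(Q^3\delta)$.

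We check \eqref{lift} for the new measure and any metric between $d$ and $d'$. Put $\eta=\delta/(t+d_{bz})$. The right side of \eqref{lift} is divided by at most $1+\eta$. On the left we use $\psi(u+s)\le e^{-2\ell s}\psi(u)$ for $s\ge0$.
\begin{itemize}
\item The contribution of the mass at $z$ is divided by at least $1+2\eta$.
\item Let $x\ne z$ and $b\ne z$. A non-zero contribution has $D<t+d_{bz}$. It is multiplied by at most $1-\ell^2\delta/(2\max(D,t))\le1-2\eta$.
\item Let $x\ne z$ and $b=z$. A non-zero contribution has $D<t+\delta$, so $t\ge d_{\min}/2$. The change of metric adds at most $3\ell\eta(\psi+k^{-2})$ to $\psi$, and the raising multiplies the result by at most $1-\ell^2\eta/3$.
\end{itemize}
So the left side is divided by $1+2\eta$, apart from an added $3\ell\eta/k$ in the last case, where $\eta$ is small. If it was at least $\frac12$, it is therefore divided by at least $1+\eta$. Otherwise it remains below $1$. In both cases \eqref{lift} holds.

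Now move the metric linearly from $d$ to $d'$. Differentiating $\pi_{x,\tau}$ and using \eqref{osc}, we see that $\ip f{\pi_{x,\tau}}$ and $r(x,\tau)$ change at rate $\tO(\delta/N(z,\tau+d_{xz}))$ for smooth $f$. This costs $\tO(Q^3\delta)$ in all.

It remains to vary $G$. By Lemma \ref{grad}(ii), $\ip\nu{G\nu}$ changes at rate $\tO(Q^2\delta)$. The entry $G_{xx}$ changes at rate at most $\delta\sum_ys_{xy}^2$, where $s_{xy}=(G_{zx}-G_{yx})/d_{zy}$. Apply Lemma \ref{grad}(i) to $Gf$ for all $f$ with $|f|\le1$. This gives $\sum_x|s_{xy}|=O(1/N(z,d_{zy}))$, so $\sum_{x,y}s_{xy}^2=O(1)$. The second term of $F$ thus changes at rate $\tO(Q\delta)$. As $\tO(Q^3)\le k^{37\eps}$, the proof is complete.\qed

\subsection*{Proof of Theorem \ref{dense}}
Put $c=(1-e^{-\eps^2/5})/2$ and $\beta=c/8$. We shall need the softened count
\[
\tN(z,T)=\sum_x\min\bigl(1,k^{1-d_{zx}/T}\bigr),\qquad N[z,T]\le\tN(z,T)\le2N[z,2T].
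\]

\step{Step 1: the potential of one ball}
Fix a site $z$ and a radius $T$. Write $|x|=d_{zx}$, $t=T/(2\ell)$ and $X=\{x:|x|\le T\}$. Define
\[
\begin{gathered}
n=\tN(z,T),\qquad\varphi_x=(e^{-|x|/t}-k^{-2})_+,\qquad m=\sum_x\varphi_xq_x,\\
p_0=\frac T{q(z,T)},\qquad I_x=\frac{mp_0}{T+|x|}.
\end{gathered}
\]
Note that $I_x\le2$. With $m_1=B^2k^{9\eps}n^{1+2\eps}$, the ball will carry the weight
\[
\alpha=\bigl(\min(1,m/m_1)^{10\ell}-k^{-10}\bigr)_+ .
\]
This vanishes for $m\le m_1/e$, and one jump changes $m$ by at most $1$. So in Steps 1 to 4 we may assume that $m\ge m_1/3$.

Take four parameters $\theta,p,W,\xi$ in the ranges
\begin{equation}\label{range}
\begin{gathered}
\frac m{nB^2}\le\theta\le\frac{em}{nB^2},\qquad p_0\le p\le ep_0,\\
k^{2\eps}\le Wn\le k^{3\eps},\qquad0\le\xi\le\xi^*:=t\log\frac T{n\theta p}.
\end{gathered}
\end{equation}
Here $0<\xi^*\le T/2$. Put $\Theta=\theta e^{\xi/t}$, $H=\Theta p$ and $\omega=q/\Theta$. Define
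\[
h_x=H\min\Bigl(1,\frac{(\xi-|x|)_+}{\beta t}\Bigr),\qquad
\chi_x=\min\Bigl(1,\frac{(\xi+2t-|x|)_+}t\Bigr),
\]
and let $\lambda=1+\chi\omega$ on $X$. Then
\begin{equation}\label{size}
\begin{gathered}
\Theta\ge\tfrac13k^{9\eps}n^{2\eps},\qquad nH\le T,\qquad\Lip h\preceq H/T\le1/n,\\
\omega[z,\xi+3t]+|\lambda|=O(B^2n).
\end{gathered}
\end{equation}
Let $\V$ be the set of $W$-Lipschitz functions $v$ on $X$ with $0\le v\le h$. Extended by zero, they are $W$-Lipschitz on all sites. Define
\[
\Qf(v)=\D_\lambda(v)+\sum_{x:\,h_x>0}\frac{v_x^2}{h_x},
\]
\[
V(q)=\min_\mu\Bigl\{\Psi(\mu)+\max_{v\in\V}\bigl[\ip{v-h}\omega-\ip v\mu-\tfrac12k^{-8\eps}\Qf(v)\bigr]\Bigr\},
\]
where $\mu$ ranges over the measures on $X$ of mass $|X|$. Taking $\mu\equiv1$ and $v=h$ in turn shows that $-2nH\le V\le0$. In Steps 2 and 3 the four parameters stay fixed while $q$ jumps.

\step{Step 2: optimality conditions}
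Let $\mu,v$ be optimal and put $u=h-v\ge0$. The inner problem is strongly concave. So adding a term $\ip v\tau$ to it raises the maximum by at most
\begin{equation}\label{moreau}
\ip v\tau+k^{8\eps}\Qf^*(\tau),\qquad\Qf^*(\tau)=\sup_f\{\ip f\tau-\tfrac12\Qf(f)\},
\end{equation}
where $f$ vanishes wherever $h$ does.

Write $g_b(x)=(v_b-v_x)/d_{bx}$, with $g_b(b)=0$. Call $(y,x)\in X^2$ \emph{tight} if $v_y-v_x=Wd_{xy}$. Apply Theorem \ref{psi}(i) with $\gamma=3/2$ and with $\gamma=e^{-\eps^2/10}$, and then Theorem \ref{psi}(ii). By \eqref{moreau} and the minimality of $\mu$,
\begin{gather}
\ip\mu{g_b}\le\tfrac58\ \text{ for all }b\in X,\qquad\ip\mu{g_b}\le-c\ \text{ if }\mu_b\le k^{-\eps^2/2},\label{K1}\\
\mu(x,d_{xy})\preceq1/W\ \text{ if $(y,x)$ is tight, $y\ne x$ and $\mu_x>0$.}\label{K2}
\end{gather}

Let $\sigma$ be the gradient of $\frac12k^{-8\eps}\Qf$ at $v$. By \eqref{size},
\begin{equation}\label{sigma}
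|\sigma_x|\le k^{-4\eps}\lambda_x,\qquad W\sum_x|\sigma_x|=o(1).
\end{equation}
The Lagrange conditions for $v$ say that, on $X$,
\[
\omega-\mu-\sigma=o'-s+\sum f_{yx}(e_y-e_x).
\]
Here $o'\ge0$ is carried by $\{v=h\}$, $s\ge0$ by $\{v=0\}$, and $f\ge0$ by tight pairs of distinct sites. Since $\Lip h<W$, no such pair ends at a site with $v=h$, and none starts at a site with $v=0$.

Where $h>0$ put $\kappa=\omega-o'$. Where $h=0$ put $\kappa=0$ and redefine $s=\mu+\sigma$. Then $\kappa$ and $s$ are at least $-|\sigma|$ pointwise, and we absorb their negative parts into $\sigma$, keeping \eqref{sigma}. We now have
\[
0\le\kappa\le\omega,\qquad\kappa=\omega\text{ on }\{u>0\},\qquad s\ge0,\qquad s=0\text{ on }\{v>0\}.
\]
By Kantorovich duality there is a transport plan from $\kappa+s+\sigma_-$ to $\mu+\sigma_+$ that uses only tight pairs. In particular $|\kappa|\le2n$, and the mass $s$ does not move.

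We draw two consequences. First, if $(y,x)$ is tight then $g_b(y)\le g_b(x)$, by the triangle inequality and $|g_b|\le W$. Since also $\ip s{g_b}\ge0$,
\begin{equation}\label{C1}
\ip\kappa{g_b}\le\ip\mu{g_b}+o(1)\qquad(b\in X).
\end{equation}
Secondly, for all $a$ and $r$,
\begin{equation}\label{C2}
\kappa[a,r]\le\mu[a,2r]+\tO(1/W).
\end{equation}
Indeed, all but $o(1/W)$ of the mass $\kappa[a,r]$ is carried to $\mu$. Suppose that its farthest destination $x$ lies at distance $r'>2r$ from $a$. Then $x$ ends a tight pair of length at least $r'/2$, and \eqref{K2} gives $\mu[a,r']\preceq1/W$.

\step{Step 3: the drift of $V$}
Call $a$ \emph{light} if it is empty and $n^*(a)>nk^{-\eps}$. Put $\mathrm{Err}=o(1)\one_{\{|a|\le\xi+3t\}}+\tO\bigl(nH/(T+|a|)\bigr)$. We shall show that
\begin{equation}\label{driftV}
\A_aV\le\zeta+\mathrm{Err},\qquad\A_a^+V\le O(k^{3\eps})\one_{\{|a|\le\xi+3t\}}+\mathrm{Err}.
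\end{equation}
Here $\zeta=0$ if $|a|\ge\xi$, and $\zeta=1$ otherwise. If $a$ is light and $|a|\le\xi-\beta t$, we may take $\zeta=-c$, except for a set of $W$ of measure $o(\ell)$ with respect to $dW/W$.

Keep $\mu$ fixed and move a server from $x$ to $a$. By \eqref{moreau}, $V$ increases by at most
\[
\frac{u_x-u_a}\Theta+\frac{k^{8\eps}}{\Theta^2}\Qf^*(e_a-e_x)+(\text{the effect of changing }\lambda).
\]
We first show that the last two terms, summed with weights $q_x/d_{ax}$, are within $\mathrm{Err}$.

We have $\Qf^*(e_a-e_x)\le h_a+h_x$. So the sites with $d_{ax}\ge t/2$ contribute
\[
\tO(k^{-\eps})\bigl(\one_{\{h_a>0\}}+B^2nH/(T+|a|)\bigr).
\]
The nearer sites contribute only if $|a|\le\xi+t/2$, and then $\chi=1$ on them. By Lemma \ref{grad} and \eqref{sums} they contribute $O(k^{-\eps})\sum\omega_x/\lambda(a,d_{ax})=o(1)$.

For every $v\in\V$, the function $\Gamma$ of Lemma \ref{grad} is at most $|\lambda|WH$ and is $3|\lambda|W^2$-Lipschitz. So the effect of changing $\lambda$ is
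\[
O\bigl(k^{-8\eps}|\lambda|W\min(Wd_{ax},H)/\Theta\bigr),
\]
and it vanishes unless $\chi_a+\chi_x>0$. Now $k^{-8\eps}|\lambda|W=O(B^2k^{-5\eps})$. The sum of $\omega_x\min(W,H/d_{ax})$ over the relevant $x$ is $O(B^2k^{3\eps})$ if $|a|\le\xi+3t$, and $\tO(B^2nH/(T+|a|))$ otherwise. This too is within $\mathrm{Err}$.

It remains to bound the first-order term
\[
U=\sum_{x\ne a}\omega_x\frac{u_x-u_a}{d_{ax}}.
\]
Its positive summands are carried by $\kappa$, and $(u_x-u_a)/d_{ax}\le\min(2W,h_x/d_{ax})$. This proves the second half of \eqref{driftV}. If $|a|\ge\xi$ then $h_a=0$, so $h_x/d_{ax}\preceq H/(T+|a|)$, and the first half follows as well. If $|a|<\xi$ then
\begin{equation}\label{U}
U\le\ip\kappa{g_a}+2n\Lip h-u_a\sum_{x\ne a}\frac{\omega_x-\kappa_x}{d_{ax}} .
\end{equation}
By \eqref{K1} and \eqref{C1} we may take $\zeta=1$.

Now let $a$ be light, with $|a|\le\xi-\beta t$, so that $h_a=H$. We have $\omega(a,0)=0$ and $\omega(a,T)\ge T/(2H)\ge n/2$. So we may define $r_0<r_1<T$ by
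\[
\omega(a,r_0)=\frac1{BW},\qquad\omega(a,r_1)=\frac BW .
\]
Then $r_1\ge B^2r_0$ and $r_0\le2H/(BW)$. The ball $Y$ of radius $r_0$ about $a$ therefore lies in $X$. Since $|g_a(x)-g_b(x)|\le4Wd_{ab}/(d_{ab}+d_{ax})$,
\begin{equation}\label{near}
\ip\kappa{g_a}\le\ip\kappa{g_b}+4/B\qquad(b\in Y).
\end{equation}
There are four cases.

\emph{Case 1: some $b\in Y$ has $\mu_b\le k^{-\eps^2/2}$.} Then \eqref{K1}, \eqref{C1}, \eqref{U} and \eqref{near} give $\zeta=-c$.

\emph{Case 2: some $b\in Y$ has $v_b=0$.} Then $\ip\kappa{g_b}\le0$ and $u_a\ge H-Wr_0\ge H/2$. The term subtracted in \eqref{U} is at least
\[
\frac H{2T}\bigl(\omega(a,T)-2n\bigr)\ge\frac14-\frac{nH}T .
\]
With \eqref{near} this gives $\zeta=-c$.

\emph{Case 3: some tight pair $(y,b)$ has $b\in Y$, $\mu_b>0$ and $d_{ay}>r_1$.} As $v_y\le h_y$, we have $u_a\ge Wr_1/4$. By \eqref{K2}, $\mu(a,2r_1)\preceq1/W$. Integrating \eqref{C2} against $r_1(r_1+r)^{-2}dr$ gives $\kappa(a,r_1)\preceq1/W$. Hence the term subtracted in \eqref{U} is at least
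\[
\frac{u_a}{r_1}\bigl(\omega(a,r_1)-\kappa(a,r_1)\bigr)\ge\frac B8,
\]
and again $\zeta=-c$.

\emph{Case 4: none of the above.} All the mass $\mu(Y)$ then comes from $\kappa+\sigma_-$ within distance $r_1$ of $a$. So, by \eqref{sigma},
\[
k^{-\eps^2/2}N[a,r_0]\le2\omega[a,r_1]+k^{-4\eps}N[a,r_1].
\]
Put $N_1=N[a,B^4r_1]$. We claim that $\omega[a,r_1]\le k^{-\eps^2}N_1$. If $N_1\le nk^{-\eps}$, then \eqref{crowd} fails for $r_1$ because $a$ is light, and \eqref{size} gives $\omega[a,r_1]\le3B^3k^{-2\eps^2}N_1$. Otherwise $\omega[a,r_1]\le2B/W\le2Bk^{-\eps}N_1$. This proves the claim, and so
\begin{equation}\label{bad}
N[a,B^4r_1]\ge k^{\eps^2/3}N[a,r_0].
\end{equation}

On the interval $[r_0,B^4r_1]$ the function $\omega(a,\cdot)$ lies between $1/(BW)$ and $B^5/W$, and $\omega$ does not depend on $W$. Values of $W$ whose ratio is at least $B^7$ thus give disjoint intervals. As $1\le N\le k$, at most $3/\eps^2$ of any such family can satisfy \eqref{bad}. So Case 4 occurs only for a set of $W$ of measure $O(\log B)=o(\ell)$. This proves \eqref{driftV}.

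\step{Step 4: averaging}
Integrating over the ranges \eqref{range}, define
\[
\bar V=\frac1{\eps\ell}\int Ve^{-\xi/t}\,\frac{d\xi}t\,\frac{dW}W\,\frac{dp}p\,\frac{d\theta}\theta,\qquad
Z=Z_{z,T}=\alpha\Bigl(\frac{m^{1+1/\ell}p_0}B+\bar V\Bigr).
\]
The integrand is $O(mp_0/B^2)$. Hence $\bar V=\tO(mp_0/B^2)$ and $0\le Z=O(mp_0)$. Changing $m$, $p_0$ or $n$ in the limits of integration changes $\bar V$ by $\tO(mp_0/B^2)$ times the change in their logarithms. We claim that
\begin{equation}\label{driftZ}
\A_aZ\le k^{-9}+\begin{cases}-\frac c8\alpha\varphi_a&\text{if $a$ is light},\\ 3\alpha\varphi_a&\text{always},\end{cases}
\qquad\A_a^+Z\preceq k^{3\eps}(\varphi_a+I_a).
\end{equation}

First integrate \eqref{driftV} with the limits held fixed. The error terms give $o(\varphi_a)+\tO(I_a/B^2)$, and $\zeta$ gives at most $2\varphi_a$. If $a$ is light and $|a|\le\xi^*$, the integral of $\zeta$ over $\xi$ and $W$ is at most
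\[
e^{-|a|/t}\bigl(1-e^{-\beta}-\tfrac c2e^{-\beta}\bigr)+e^{-\xi^*/t}\le-\tfrac c4\varphi_a+O(I_a/B^2).
\]
If $|a|>\xi^*$,  then $\varphi_a=O(I_a/B^2)$ and $\zeta=0$, so the last bound still holds.

Next consider the changes in $p_0$ and $m$. Since $1/p_0=\sum_xq_x/(T+|x|)$,
\[
\sum_{x\ne a}\frac{q_x}{d_{ax}}\Bigl|\frac1{T+|a|}-\frac1{T+|x|}\Bigr|\le\frac{1/p_0}{T+|a|}.
\]
A single jump changes $m$ and $p_0$ by a factor $1+O(1/m)$. Let $m^\pm=\sum_{x\ne a}q_x(\varphi_a-\varphi_x)_\pm/d_{ax}$. Directly from the definition of $\varphi$,
\[
p_0m^+\preceq\varphi_a+I_a/k,\qquad I_a-2\varphi_a\le p_0m^-\preceq I_a .
\]
Write $\alpha^+=\alpha+k^{-10}$. Then $\alpha$ increases with $m$, and $d\alpha/dm=O(\ell\alpha^+/m)$. The changes in $\alpha$ and in the limits therefore contribute $\tO(\alpha^+(\varphi_a+I_a)/B^2)$ to the drift of $\alpha\bar V$. The first term of $Z$ has drift at most
\[
\frac{\alpha m^{1/\ell}I_a}B\Bigl(1-\Bigl(1+\frac1\ell\Bigr)+O\Bigl(\frac1m\Bigr)\Bigr)+\tO\Bigl(\frac{\alpha^+(\varphi_a+I_a/k)}B\Bigr).
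\]
The first part of this is below $-\alpha I_a/(2\ell B)$, which absorbs all the terms $\tO(\alpha I_a/B^2)$ and $\tO(\alpha I_a/(kB))$. The terms carrying $k^{-10}$ total at most $k^{-9}$. This proves the first bound in \eqref{driftZ}. The same estimates, with \eqref{driftV}, give the second.

\step{Step 5: summing over balls}
For distinct sites $z,z'$ put
\[
\rho=\rho(z,z',T)=\frac1{\tN(z,4T)\,\tN(z,5d_{zz'})},
\]
and define
\[
\Phi_1=\sum_{z\ne z'}\int_{d_{zz'}/B^4}^{d_{zz'}}\Bigl(\frac kn\Bigr)^{\eps}\rho\,Z_{z,T}\,\frac{dT}T .
\]
Then $\Phi_1\ge0$. For any site $a$ and any choice of radii $T=T(z,z')\le d_{zz'}$,
\begin{equation}\label{overlap}
\sum_{z\ne z'}\rho\,\one_{\{d_{az}\le2T\}}\preceq1,\qquad\sum_{z\ne z'}\rho\,I_a\preceq1 .
\end{equation}
Indeed, if $d_{az}\le2T$ then $1/\rho\ge N[a,d_{az}]\,N[a,d_{az'}]$, which gives the first bound. If $d_{az}>2T$ then
\[
I_a\le\frac m{q(z,d_{az})}=O\Bigl(\sum_{x\in X:\,q_x>0}\frac{q_x}{q[a,d_{ax}]}\Bigr).
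\]
The second bound follows from the first, applied at each $x$, and from \eqref{sums}. Now \eqref{driftZ} and \eqref{overlap} give (R1).

Let $a$ be empty. The terms $k^{-9}$ in \eqref{driftZ} total at most $k^{-5}$. If $a$ is not crowded then it is light for every ball, and $\A_a\Phi_1\le k^{-5}$.

Suppose that $a$ is crowded, and choose $r$ in \eqref{crowd} with $N[a,B^4r]=n^*:=n^*(a)$. A ball for which $a$ is not light has $n\ge k^\eps n^*$. By \eqref{overlap}, these balls contribute at most $\tO(k^{-\eps^2})(k/n^*)^\eps$ to the drift. It is enough to show that the others contribute at most $-k^{-o(1)}(k/n^*)^\eps$.

By \eqref{crowd}, $2n^*\le k$. Let $r_2$ be the least radius with $N[a,r_2]\ge2n^*$. By the pigeonhole principle there is $R\in[r_2,Br_2]$ with $N[a,12R]\le k^{o(1)}N[a,R]$. Consider the triples with
\[
B^4r<d_{az'}\le R,\qquad d_{az'}/B^3\le T\le d_{az'}/B^2,\qquad d_{az}\le T/(4\ell).
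\]
They lie in the range of integration, and $Br\le T\le r_2/B$. So $n\le4n^*$, and $a$ is light. Also $\varphi_a\ge1/2$ and $m\ge q[a,r]/3\ge m_1$, so that $\alpha\ge1/2$.

There are at least $N[a,R]/2$ choices of $z'$, and $\tN(z,5d_{zz'})\le2N[a,12R]$. For each $z'$ and $T$,
\[
\sum_z\frac1{\tN(z,4T)}\ge\frac{N[a,T/(4\ell)]}{2N[a,9T]} .
\]
Average the logarithm of $N[a,9T]/N[a,T/(4\ell)]$ over the range of $\log T$, which has length $\sqrt\ell$. By telescoping, the average is $O(\sqrt\ell\log\ell)=o(\ell)$. Jensen's inequality now shows that these triples have total weight at least $k^{-o(1)}$ with respect to $\rho\,dT/T$. With \eqref{driftZ}, this gives $\A_a\Phi_1\le-k^{-\eps}$.

\step{Step 6: property (R2)}
Make a small $\delta$-move at $b$, and denote new quantities by primes. It is enough to bound the change in $\Phi_1$ to first order in $\delta$.

First hold $X$ and the four parameters fixed. If $b\notin X$ then $V$ is unchanged. Otherwise, given $v\in\V$, put
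\[
v'_x=\min\Bigl(h'_x,\ \min_{y\in X}(v_y+Wd'_{xy})\Bigr).
\]
Then $v'\in\V'$ and $|v'-v|=O(W\delta)$. The function $(s,d)\mapsto s^2/d$ is Lipschitz on the cone $|s|\le Wd$, and so is $(v,h)\mapsto v^2/h$ on $0\le v\le h$. Also $|\lambda'_x-\lambda_x|\le\omega_x\delta/t$. So, by \eqref{size}, the bracket in the definition of $V$ changes by $O(B^2nW\delta)$. Using Theorem \ref{psi}(iii), and then exchanging the two metrics, we get $|V'-V|\le k^{4\eps}\delta$.

Next, the logarithms of $m$, $p_0$, $n$ and $\rho$ each change by $\tO(\delta/(T+d_{bz}))$. The effect on the integrand of $\Phi_1$ is $\tO(k^\eps\rho I_b\delta)$. By \eqref{overlap}, these two kinds of change total $\tO(k^{5\eps}\delta)$.

The limits of integration for $T$ move only if $b\in\{z,z'\}$, and then by a relative amount $O(\delta/d_{zz'})$. This contributes $O(k^\eps\rho I_b\delta)$ for each pair, and \eqref{overlap} applies again.

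Finally, $X$ changes only when $T$ is within $\delta$ of $d_{zb}$ (if $b\ne z$), or of some $d_{zx}$ (if $b=z$). Since $Z=O(T)$, each such interval contributes $O(k^\eps\rho\delta)$. In the first case the total is $\tO(k^\eps\delta)$ by \eqref{overlap}. In the second it is so because $1/\rho\ge N[z,d_{zx}]\,N[z,d_{zz'}]$. Hence $\Phi_1$ is $k^{6\eps}$-regular.\qed

\end{document}
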